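\documentclass[12pt,a4paper]{amsart}

\usepackage{amsfonts,amssymb,amsmath,amsthm,hyperref}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section} \numberwithin{theorem}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title{Edge universality for asymmetric exclusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the fluctuations of the leading particles of ASEP are universal. For any irreducible finite range exclusion process on $\Z$ with positive drift, and any initial condition with a right-most particle, these particles are close to Brownian motions with asymmetric collisions, which depend on the jump rates through a single parameter $q$. This gives discrete Hermite and random matrix limits for a fixed number of particles, and the GUE Tracy--Widom limit for the $m$th particle at time $t$ when $1\ll m\le t^{\alpha}$, $\alpha<3/20$. The main tool is a logarithmic bound on the entropy produced by the leading particles.
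\end{abstract}

\maketitle

\section{Introduction}

An exclusion process is a system of particles on $\Z$, at most one per site, in which every particle tries to jump by $z$ with rate $p(z)$ and does so if the destination is vacant. The choice $p(1)=1$, $p(-1)=q\in[0,1)$ gives the Asymmetric Simple Exclusion Process (ASEP). Its limit distributions are known thanks to exact formulas, and these formulas are lost as soon as one allows a jump of length two.

Number the particles from right to left, $x_1(t)>x_2(t)>\dots$. For ASEP with the step initial condition, Tracy--Widom \cite{TW2} found the limit law of $x_m(t)$ for fixed $m$, and Borodin--Olshanski \cite{BO} expressed it through the discrete Hermite ensemble. Borodin--Bufetov \cite{BB} then treated finitely many particles by coloring them with a Mallows permutation. In contrast with the limits in the bulk, all these laws depend on $q$. One could therefore suspect that they are special to ASEP.

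In this paper we show that they are universal. Take any irreducible finite range $p$ with drift $\gamma=\sum zp(z)>0$, and set
$$
\sigma^2=\sum_z z^2p(z),\qquad q=\frac{\sigma^2-\gamma}{\sigma^2+\gamma}.
$$
Our main result, Theorem \ref{th:coupling}, couples the leading particles of this process, with an explicit error, to a system of reflected Brownian motions determined by $q$. It holds for any initial condition with a right-most particle, finite or infinite. We also allow a reversible speed change, so the process need not be attractive. There are two asymptotic consequences.

First, for fixed $m$ the first $m$ particles have the same diffusive limit as those of ASEP with the above $q$ (Theorem \ref{th:fixed}). For example, the process with $p(1)=p(2)=1$, whose particles never jump to the left, has the edge of ASEP with $q=1/4$. We also identify the random matrices that replace GUE for $q>0$: The last of $K$ particles behaves as the extreme eigenvalue of the $K\times K$ Moshe--Neuberger--Shapiro ensemble \cite{MNS}.

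Second, we let $m$ grow. For the step initial condition, $m\to\infty$, and $m\le t^\alpha$ with $\alpha<3/20$, we prove that
$$
\frac{\gamma t-2\sqrt{\gamma t m}-x_m(t)}{\sqrt{\gamma t}\,m^{-1/6}}
$$
converges to the GUE Tracy--Widom distribution (Theorem \ref{th:KPZ}). This confirms the Kardar--Parisi--Zhang (KPZ) prediction for all these non-integrable models in a polynomial window at the edge of the rarefaction fan. We do not reach the bulk, where $m$ is proportional to $t$.

Fluctuations of exclusion processes with longer jumps were studied at positive density by Quastel--Valk\'o \cite{QV} and Quastel--Sarkar \cite{QS}, and under weak asymmetry by Dembo--Tsai \cite{DT}. For symmetric $p$ the leading particles have Gumbel type limits, as shown by Conroy--Sethuraman \cite{CS}. For asymmetric $p$ with longer jumps and the step initial condition, we are not aware of an earlier limit law even for $x_1(t)$. The Brownian system that we obtain is known, see \cite{HR,KPS,SS,Sa}; in \cite{KPS} it is derived from finite systems with nearest neighbor jumps, and for $q=0$ it is the edge of the Warren process \cite{W}. The idea of reaching the Tracy--Widom law through a Brownian approximation in a thin regime is due to Baik--Suidan \cite{BS} and Bodineau--Martin \cite{BM}, who applied it to last passage percolation.

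A last passage time is a Lipschitz function of independent random walks by definition. For an exclusion process such a description emerges only after one knows that the leading particles rarely meet in groups of three, although infinitely many particles press on them from behind. Proving this is the main step of the paper. It is done in Section \ref{sec:entropy}, where we show that the flux of entropy between the first $n$ particles and the rest has a favorable sign. Exact solvability enters only in Section \ref{sec:law}, in order to find the distribution of the Brownian system.

\section{Exclusion processes}

\subsection{Definition and properties}
\label{sec:def}

Let $\N=\{1,2,\dots\}$ and fix $R\in\N$. Let $p:\Z\to\R_{\ge0}$ be supported in $0<|z|\le R$. We assume that its support generates the group $\Z$, and that
$$
\gamma:=\sum_z zp(z)>0 .
$$
For a configuration $\eta\subset\Z$, let $a(x,y;\eta)=a(y,x;\eta)\ge0$ be a translation invariant function that vanishes unless $0<|x-y|\le R$. We assume that it depends only on the occupation of the sites $w\ne x,y$ with $|w-x|\le R$ and $|w-y|\le R$. Our \emph{exclusion process} is the Markov process in which a particle at $x$ jumps to a vacant site $y$ with rate
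$$
c(x,y;\eta):=p(y-x)+a(x,y;\eta).
$$
The usual exclusion process is the case $a=0$. We denote the generator by $L$.

A lone particle jumps by $z$ with rate $\bar p(z):=p(z)+a(0,z;\emptyset)$, and its drift is $\gamma$. Set
\begin{equation}
\label{eq:q}
\sigma^2:=\sum_z z^2\bar p(z),\qquad q:=\frac{\sigma^2-\gamma}{\sigma^2+\gamma},\qquad \theta:=\frac{\sigma^2+\gamma}{2}.
\end{equation}
Since $z^2\ge z$ for integers, we have $0\le q<1$. For ASEP this is the usual $q$.

We start from a deterministic configuration of $K\in\N\cup\{\infty\}$ particles that has a right-most one. Let $x_1(t)>x_2(t)>\dots$ be the occupied sites at time $t$. We call the index the \emph{rank}; a particle changes its rank when it jumps over another one. Each $x_j$ makes jumps of size at most $R$ with a bounded rate. The \emph{gaps} are $g_j:=x_j-x_{j+1}\ge1$, with $g_0=\infty$, and $g_K=\infty$ for finite $K$. Unless stated otherwise, $c$ and $C$ are positive constants that depend only on the rates.

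We will use the irreducibility of $p$ in the following form.
\begin{equation}
\label{eq:irred}
\parbox{0.82\textwidth}{There is $R'$ such that the transposition of the sites $x,x+1$ is a product of at most $C$ transpositions $(y,y+z)$ with $p(z)>0$ inside $[x-R',x+R']$.}
\end{equation}
On a given configuration, each factor acts trivially, or as a jump of positive rate, or as the reverse of such a jump.

Call a real matrix \emph{balanced} if all its row and column sums vanish. Let $L^+$ and $L^-$ be the generators of the processes with rate one jumps by $+1$ and by $-1$, respectively. On finite configurations $L^+$ is balanced, since each block of consecutive particles gives one incoming and one outgoing transition. Define the \emph{windows} $W_x:=[x-R,x+R]$.

\begin{lemma}
\label{lem:decomp}
We have $L=\gamma L^++\sum_{x\in\Z}G_x$, where the $G_x$ are translates of each other, and $G_x$ is a balanced matrix acting on the configurations in $W_x$. Its off-diagonal entries, which may be negative, correspond to single jumps inside $W_x$.
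\end{lemma}

\begin{proof}
For $z\ne0$, let $C_{x,z}$ be the generator on the sites between $x$ and $x+z$ with rate one jumps from $x$ to $x+z$ and rate one unit steps in the opposite direction. This is the totally asymmetric process on a ring of $|z|+1$ sites, so it is balanced. Let $S_x$ be the generator of exchanges between $x$ and the sites $y>x$ with rates $a(x,y;\eta)$. It is symmetric, hence balanced. Put
$$
G_x:=\sum_z p(z)C_{x,z}-\beta C_{x,1}+S_x,\qquad \beta:=\sum_{z>0}zp(z).
$$
Then $\sum_xG_x=L+\beta L^-+(\beta-\gamma)L^+-\beta(L^++L^-)=L-\gamma L^+$.
\end{proof}

\begin{remark}
Decompositions into cycles are a standard tool for exclusion processes with zero drift, see \cite{V}.
\end{remark}

\subsection{Two particles}

Let $K=2$. The gap is then a Markov chain on $\N$, whose generator we denote by $L_2$. By Lemma \ref{lem:decomp} it preserves the counting measure. From a state $g>R$ it jumps by $z$ with rate $\bar p(z)+\bar p(-z)$. Define functions of the gap by
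$$
u(g):=Lx_1-\gamma,\qquad v(g):=Lx_2-\gamma .
$$
Both vanish for $g>R$. The next lemma is the source of formula \eqref{eq:q}.

\begin{lemma}
\label{lem:sums}
We have $\sum_g u(g)=q\theta$ and $\sum_g v(g)=-\theta$.
\end{lemma}

\begin{proof}
We need to show that $\sum_g(u+v)=-\gamma$ and $\sum_g(u-v)=\sigma^2$.

The first sum is the total excess drift, compared with lone particles, of all jumps from $x$ to $y$ in the presence of a particle at $w$. Here $(x,y,w)$ is taken modulo translations. The blocked jumps, $w=y$, contribute $-\sum_z z\bar p(z)=-\gamma$. Any other triple contributes $(y-x)\big(a(x,y;\{w\})-a(x,y;\emptyset)\big)$, which cancels with the contribution of $(y,x,w)$.

For the second sum take $\varphi(g)=\min(g-n,0)$ with $n>3R$. By invariance, $\sum_gL_2\varphi(g)=0$. The states $g\le R$ contribute $\sum_g(u-v)$, and the others contribute
$$
-\sum_{z>0}\big(\bar p(z)+\bar p(-z)\big)\sum_g\big(z-|g-n|\big)_+=-\sigma^2.\qedhere
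$$
\end{proof}

\begin{lemma}
\label{lem:corrector}
Let $w:\N\to\R$ have finite support and zero sum. There exists a bounded function $\chi$ such that $L_2\chi=w$ and $|\chi(g+1)-\chi(g)|$ decays exponentially in $g$.
\end{lemma}

\begin{proof}
All large states communicate, and the unoriented transition graph is connected by \eqref{eq:irred}. The states that do not lead to large states form a finite set with no outgoing transitions. As $L_2$ is balanced, this set has no incoming transitions either, so it is empty. The same argument applies to the states that cannot be reached from large states. Thus the chain is irreducible. It is recurrent, because outside a finite set it is a symmetric walk with bounded steps.

Let $\tau$ be the hitting time of $1$, and put $\chi(g):=-\E_g\int_0^\tau w(g(t))\,dt$. This function is bounded, and $L_2\chi=w$ away from $1$. The occupation measure of an excursion from $1$ is proportional to the invariant measure, so $L_2\chi(1)=-\sum_{g\ne1}w(g)=w(1)$.

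For large $g$, the equation $L_2\chi=0$ is a linear recurrence with constant coefficients. Since the support of $p$ generates $\Z$, its only characteristic root on the unit circle is $1$. A bounded solution is therefore a constant plus an exponentially decaying function.
\end{proof}

\section{Entropy of the leading particles}
\label{sec:entropy}

In this section $T\ge2$, and $K=\infty$ until Section \ref{sec:collisions}. All bounds are uniform in the initial condition.

\subsection{Dirichlet forms}

Let $P_n$ be the distribution of $(x_1,\dots,x_n)$ at time $t$, viewed as a function on $n$-point configurations $X$. If the site to the right of the $j$th particle of $X$ is vacant, let $X^j$ be the result of moving this particle there. Define
$$
H_n:=\sum_XP_n(X)\ln P_n(X),\qquad I^n_j:=\sum_X\Big(\sqrt{P_n(X^j)}-\sqrt{P_n(X)}\Big)^2,\quad 1\le j\le n,
$$
where the second sum is over those $X$ for which $X^j$ is defined. Note that $I_j^n\le2$. We need three simple facts.

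First, $\E|x_j(T)-x_j(0)|\le CT$, so each $x_j(T)$ has Shannon entropy at most $C\ln T$. Hence
\begin{equation}
\label{eq:budget}
H_n(0)=0,\qquad H_n(T)\ge-Cn\ln T .
\end{equation}

Second, the triangle inequality in $\ell^2$ gives
\begin{equation}
\label{eq:triangle}
\Big(\sqrt{\textstyle\sum_i a_i}-\sqrt{\textstyle\sum_i b_i}\Big)^2\le\sum_i\big(\sqrt{a_i}-\sqrt{b_i}\big)^2,\qquad a_i,b_i\ge0 .
\end{equation}
For $j<n$, the configurations $X$ and $X^j$ have the same possible continuations to the left. Therefore
\begin{equation}
\label{eq:mono}
I_j^n\le I_j^{n'}\qquad\text{for } j<n\le n' .
\end{equation}
This argument does not apply to $j=n$, and the term $I_n^n$ will need special care.

Third, let $J\subset[1,n]$ be an interval of at most $4R+1$ ranks. Then
\begin{equation}
\label{eq:path}
\sum_{X,X'}\Big(\sqrt{P_n(X')}-\sqrt{P_n(X)}\Big)^2\le C\sum_{j\in J}I_j^n,
\end{equation}
where the sum is over the pairs whose coordinates agree outside $J$ and differ by at most $2R$ inside $J$. Indeed, one can join $X$ and $X'$ through their coordinatewise maximum by at most $C$ unit steps of ranks from $J$, and each unit step is used by at most $C$ pairs.

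\subsection{Entropy flux}

\begin{proposition}
\label{prop:flux}
There is $b\in\N$ such that for all $n\ge1$
\begin{equation}
\label{eq:flux}
H_n(T)-H_n(0)\le\int_0^T\Big(-c\sum_{j\le n-b}I_j^n+C\sum_{|j-n|\le b}I_j^{n+2b}\Big)dt .
\end{equation}
\end{proposition}

The point of this inequality is that $I_n^n$ does not appear on the right.

\begin{proof}
Take $b=3R+R'$. Write $P=P_n$ and $\mu=P_{n+2b}$. For an $(n+2b)$-point configuration $\omega$, let $F(\omega)$ be the value of $P$ at its first $n$ particles. The transitions of the first $n$ particles and their rates depend only on the sites $\ge x_n-2R$, so they are determined by $\omega$.

Let $0<s\le1/2$ be a constant to be chosen. We claim that
\begin{equation}
\label{eq:dH}
H_n(T)-H_n(0)\le\frac1s\int_0^T\mathcal E\,dt,\qquad \mathcal E:=\sum_{\omega:\,\mu(\omega)>0}\mu(\omega)\,F(\omega)^{-s}\,(LF^s)(\omega).
\end{equation}
Indeed, $P$ is continuously differentiable in $t$ as an element of $\ell^1$. For $\eps>0$, the derivative of $\sum_X\big((P+\eps)\ln(P+\eps)-\eps\ln\eps\big)$ equals $\sum_\omega\mu\,L\ln(F+\eps)$. Apply $\ln y\le(y^s-1)/s$ to every transition, integrate in time, and let $\eps\to0$. Dominated convergence applies, since for a transition $X\to X'$ the ratio $y$ is at most $\max(1,P(X')/P(X))$, and the probability flow along it is at most $CP(X)$.

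We insert the decomposition of Lemma \ref{lem:decomp} into $\mathcal E$. A \emph{class} of a window $W_x$ is the set of all configurations $\omega$ with a given restriction to the complement of $W_x$. The matrix $G_x$ preserves each class and is balanced on it. The window lies to the left of $x_n$, or to the right of $x_n$, or contains $x_n$, and this alternative is the same for all members of a class. In the first case $F$ is constant on the class, and the contribution is zero. We call the classes of the other two types \emph{inner} and \emph{boundary} ones, and write $\mathcal E=\mathcal E_1+\mathcal E_2$, where $\mathcal E_1$ comes from $\gamma L^+$ and the inner classes.

\smallskip
\emph{Step 1: The term $\mathcal E_1$.} Both $L^+$ and the inner classes act on the first $n$ particles autonomously. Together they define a balanced matrix $r(X,X')$ on $n$-point configurations. In particular, $\sum_{X\ne X'}r(X,X')(P(X')-P(X))=0$, and so
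$$
\mathcal E_1=-\sum_{X\ne X'}r(X,X')\,\Psi_s\big(P(X),P(X')\big),\qquad \Psi_s(y,y'):=(1-s)y+sy'-y^{1-s}(y')^s .
$$
The inequality of arithmetic and geometric means gives
$$
s\big(\sqrt y-\sqrt{y'}\big)^2\le\Psi_s(y,y')\le\Psi_s(y,y')+\Psi_{1-s}(y,y')\le\big(\sqrt y-\sqrt{y'}\big)^2 .
$$
The nonzero off-diagonal entries of $r$ correspond to single jumps, which are of three kinds.

a) The jump changes $x_n$. Inner classes do not do this, so $X'=X^n$ and $r=\gamma$. These jumps contribute at most $-s\gamma I_n^n$.

b) Both endpoints of the jump are greater than $x_n+2R$. Then every window that contains them is inner, so $r$ is the true rate of the jump. By \eqref{eq:irred}, for $j\le n-b$ the step $X\to X^j$ is a composition of at most $C$ such jumps of positive rate or their reverses, and each jump is used at most $C$ times. Hence these jumps contribute at most $-cs\sum_{j\le n-b}I_j^n$.

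c) The remaining jumps affect only the ranks in $[n-3R,n-1]$, and $|r|\le C$. By \eqref{eq:path} and \eqref{eq:mono} they contribute at most $C\mathcal J$, where $\mathcal J:=\sum_{|j-n|\le b}I_j^{n+2b}$.

Altogether,
\begin{equation}
\label{eq:E1}
\mathcal E_1\le-s\gamma I_n^n-cs\sum_{j\le n-b}I_j^n+C\mathcal J .
\end{equation}

\smallskip
\emph{Step 2: The term $\mathcal E_2$.} Fix a boundary class of a window $W_x$. Let $\mu_*$ be the minimum of $\mu$ on it, and let $\delta$ be the difference between the maximum and the minimum of $\sqrt\mu$. With $F=F(\omega)$ and $F'=F(\omega')$, the class contributes
$$
\sum_{\omega\ne\omega'}G_x(\omega,\omega')\,\mu(\omega)\big((F'/F)^s-1\big);
$$
here and below, terms with $\mu(\omega)=0$ are omitted. We split $\mu(\omega)=\mu_*+(\mu(\omega)-\mu_*)$.

The first part is present only if $\mu_*>0$, and then $F>0$ on the whole class. Since $G_x$ is balanced, $\sum_{\omega\ne\omega'}G_x(\omega,\omega')\ln(F'/F)=0$. Thus we may replace $(F'/F)^s-1$ by $e^{sy}-1-sy$, where $y=\ln(F'/F)$. We have
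$$
|e^{sy}-1-sy|\le\tfrac12s^2y^2e^{|y|/2}\le2s^2\big(e^{|y|/2}-1\big)^2=2s^2\,\frac{(\sqrt{F'}-\sqrt F)^2}{\min(F,F')},
$$
and $\mu_*/\min(F,F')\le\mu(\omega)/F+\mu(\omega')/F'$.

For the second part we use $\mu(\omega)-\mu_*\le2\delta\sqrt{\mu(\omega)}$ and $|(F'/F)^s-1|\le|(F'/F)^{1/2}-1|$, which give
$$
(\mu(\omega)-\mu_*)\big|(F'/F)^s-1\big|\le s^{-2}\delta^2+s^2\,\frac{\mu(\omega)}F\big(\sqrt{F'}-\sqrt F\big)^2 .
$$
Therefore the class contributes at most
$$
Cs^{-2}\delta^2+Cs^2\sum_{\omega,\omega'}\frac{\mu(\omega)}F\big(\sqrt{F'}-\sqrt F\big)^2,
$$
with the sum taken over all pairs in the class.

Now we sum over the boundary classes. Each $\omega$ belongs to $2R+1$ of them, and they involve only ranks within $2R$ of $n$. By \eqref{eq:path} applied to $\mu$, the sum of $\delta^2$ is at most $C\mathcal J$. In the second term, the weights $\mu(\omega)/F(\omega)$ sum to at most one over all $\omega$ with given first $n$ particles. So \eqref{eq:path} applied to $P$ bounds this term by $Cs^2\sum_{n-2R\le j\le n}I_j^n$. Using \eqref{eq:mono} for $j<n$, we get
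\begin{equation}
\label{eq:E2}
\mathcal E_2\le Cs^2I_n^n+Cs^{-2}\mathcal J .
\end{equation}

\smallskip
The constants in \eqref{eq:E1} and \eqref{eq:E2} do not depend on $s$. Since $\gamma>0$, we can fix $s$ so small that $Cs^2\le s\gamma$. Then $I_n^n$ drops out, and \eqref{eq:dH} gives the claim.
\end{proof}

\begin{proposition}
\label{prop:production}
For all $m\ge1$ we have
$$
\int_0^T\sum_{j\le m}I_j^{m+1}\,dt\le Cm\ln T .
$$
\end{proposition}

\begin{proof}
Write $\bar I_j^n=\int_0^TI_j^n\,dt$ and $w_n=e^{-n/\Lambda}$, where $\Lambda\ge b$. Consider the convergent sums
$$
U:=\sum_nw_n\sum_{j\le n-b}\bar I_j^n,\qquad V:=\sum_jw_j\bar I_j^{j+3b}.
$$
Multiply \eqref{eq:flux} by $w_n$ and sum over $n$. By \eqref{eq:budget} and \eqref{eq:mono} we obtain $U\le C\Lambda^2\ln T+CV$. On the other hand, keeping in $U$ only the terms with $n\ge j+3b$ and using \eqref{eq:mono}, we see that $U\ge c\Lambda V$. Hence there is a constant $\Lambda_0$ such that $U\le C\Lambda^2\ln T$ for all $\Lambda\ge\Lambda_0$.

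Take $\Lambda=\max(m,\Lambda_0)$. The terms of $U$ with $j\le m$ and $n\ge m+b$ give $U\ge c\Lambda\sum_{j\le m}\bar I_j^{m+1}$, again by \eqref{eq:mono}.
\end{proof}

\begin{remark}
Controlling local equilibrium by entropy production is the method of Guo--Papanicolaou--Varadhan \cite{GPV}, and summing the entropies of marginals with exponential weights is an idea of Fritz \cite{F}. Here the marginals are taken in rank rather than in space, and the sign of the flux is what makes the bound logarithmic in $T$.
\end{remark}

\subsection{Collision times}
\label{sec:collisions}

\begin{proposition}
\label{prop:collisions}
For any $K\le\infty$, $j\ge1$, and $g,g'\in\N$, we have
\begin{align}
\label{eq:pair}
\int_0^T\Prob\big(g_j(t)=g\big)\,dt&\le Cj\sqrt T\ln T,\\
\label{eq:triple}
\int_0^T\Prob\big(g_j(t)=g,\ g_{j+1}(t)=g'\big)\,dt&\le Cj^2\ln^2T .
\end{align}
\end{proposition}

\begin{proof}
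It is enough to treat $K=\infty$. Indeed, for finite $K$ we can fill all sites to the left of $-n$. With probability tending to one as $n\to\infty$, the new particles do not interact with the old ones before time $T$.

Use $x_{j+2},g_1,\dots,g_{j+1}$ as coordinates of the first $j+2$ particles. Increasing $g_i$ by one amounts to moving the particles $1,2,\dots,i$ to the right, one after another. By the Cauchy--Schwarz inequality, the sum of squared increments of $\sqrt{P_{j+2}}$ in the direction $g_i$ is at most $i\sum_{k\le i}I_k^{j+2}$. Put
$$
\psi_1(g):=\Prob(g_j=g)^{1/2},\qquad \psi_2(g,g'):=\Prob(g_j=g,\ g_{j+1}=g')^{1/2}.
$$
By \eqref{eq:triangle}, the sums of their squared increments over the edges of $\N$ and $\N^2$, respectively, are at most $D:=2(j+1)\sum_{k\le j+1}I_k^{j+2}$. Proposition \ref{prop:production} gives $\int_0^TD\,dt\le Cj^2\ln T$.

Any $\Lambda$ consecutive integers contain a point where $\psi_1^2\le1/\Lambda$. Hence $\psi_1(g)^2\le2/\Lambda+2\Lambda D$. Integrating in time with $\Lambda=\lceil\sqrt T/j\rceil$, we obtain \eqref{eq:pair} for $j\le\sqrt T$. For larger $j$ it is trivial.

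Similarly, the $\Lambda\times\Lambda$ box with lower left corner $(g,g')$ contains a point where $\psi_2^2\le\Lambda^{-2}$. The effective resistance between any two points of this box is at most $C\ln\Lambda$, see \cite[Chapter 2]{LP}. Hence $\psi_2(g,g')^2\le2\Lambda^{-2}+CD\ln\Lambda$. The choice $\Lambda=\lceil T\rceil$ gives \eqref{eq:triple}.
\end{proof}

\section{Brownian approximation}

\subsection{Brownian motions with asymmetric collisions}

Let $\|\cdot\|$ be the supremum norm on $[0,T]$. Consider $K\le\infty$ right-continuous functions $f_j$ with left limits, such that $f_1(0)\ge f_2(0)\ge\dots$. A \emph{solution of the reflection problem} with inputs $f_j$ consists of functions $y_j,\ell_j$ such that
\begin{equation}
\label{eq:reflection}
y_j=f_j+q\ell_j-\ell_{j-1},\qquad y_j\ge y_{j+1},\qquad\int_0^T(y_j-y_{j+1})\,d\ell_j=0 .
\end{equation}
The $\ell_j$ are required to be continuous, nondecreasing, and zero at time zero. We set $\ell_0=0$. For finite $K$ we set $\ell_K=0$, and for $K=\infty$ we require that $q^n\|\ell_n\|\to0$. In words, a collision pushes the front particle forward $q$ times as much as it pushes the rear one back.

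\begin{lemma}
\label{lem:stability}
For two solutions with inputs $f_j$ and $f_j'$, and any finite $m\le K$, we have
$$
\max_{j\le m}\big(\|y_j-y_j'\|+\|\ell_j-\ell_j'\|\big)\le C\sum_iq^{(i-m-1)_+}\|f_i-f_i'\|,
$$
where $C$ depends only on $q$, and $0^0=1$.
\end{lemma}

\begin{proof}
Skorokhod's formula for the nonnegative function $y_j-y_{j+1}$ reads
\begin{equation}
\label{eq:Skorokhod}
(1+q)\ell_j(t)=\sup_{t'\le t}\big(q\ell_{j+1}+\ell_{j-1}-f_j+f_{j+1}\big)_+(t').
\end{equation}
Let $\delta_j=\|\ell_j-\ell_j'\|$ and $\eps_j=\|f_j-f_j'\|+\|f_{j+1}-f_{j+1}'\|$. For $j<K$ we get $(1+q)\delta_j\le q\delta_{j+1}+\delta_{j-1}+\eps_j$, that is,
$$
\delta_j-\delta_{j-1}\le q(\delta_{j+1}-\delta_j)+\eps_j .
$$
Iterating, and using $\delta_K=0$ or $q^n\delta_n\to0$, we find $\delta_j-\delta_{j-1}\le\sum_{j\le i<K}q^{i-j}\eps_i$. Summation gives $\delta_j\le(1-q)^{-1}\sum_{i<K}q^{(i-j)_+}\eps_i$, and the bound for $y_j$ follows from \eqref{eq:reflection}.
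\end{proof}

In particular, a solution is unique. For finite $K$ and continuous inputs it exists by \cite{HR}. For $K=\infty$ it exists when the inputs are continuous and $\|f_j-f_j(0)\|=O(j)$. To see this, solve the problem for the first $n'$ inputs. Comparison with the constant inputs $f_j(0)$ gives $\|\ell_n\|=O(n^2)$ uniformly in $n'$. The first $n<n'$ functions solve the $n$-particle problem with $f_n$ replaced by $f_n+q\ell_n$. By Lemma \ref{lem:stability}, the solutions thus form a Cauchy sequence in each coordinate, and the limit satisfies \eqref{eq:Skorokhod}.

Let $B_1,B_2,\dots$ be independent standard Brownian motions. We denote by $Y^K=(Y_j^K)$ the solution with $K$ particles and inputs $B_j$. Its distribution depends only on $K$ and $q$, and it is invariant under Brownian scaling.

\subsection{The coupling}

\begin{theorem}
\label{th:coupling}
Consider an exclusion process from Section \ref{sec:def}, started from any configuration of $K\le\infty$ particles with a right-most one. Let $T\ge2$, and let $q$ be given by \eqref{eq:q}. The process can be coupled with independent standard Brownian motions $B_j$ so that the solution $(Y_j)$ of the reflection problem with inputs $x_j(0)+j+\sigma B_j$ satisfies
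$$
\E\max_{j\le m}\sup_{t\le T}\big|x_j(t)+j-\gamma t-Y_j(t)\big|\le C\big(m^{3/2}T^{1/4}+m^3\big)\ln^2T
$$
for all finite $m\le K$. The constant $C$ depends only on the rates.
\end{theorem}

\begin{proof}
For two families of processes indexed by $j$, write $A_j\approx A_j'$ if
$$
\E\|A_j-A_j'\|\le C\big(j^{1/2}T^{1/4}+j^2\big)\ln^2T .
$$
Put $y_j(t):=x_j(t)+j-\gamma t$ and $\ell_j(t):=\theta\int_0^t\one\{g_j=1\}\,dt'$. Since $y_j-y_{j+1}=g_j-1$ and $\|\ell_j\|\le\theta T$, these functions solve the reflection problem with inputs $f_j:=y_j-q\ell_j+\ell_{j-1}$. By Lemma \ref{lem:stability}, it suffices to prove that
\begin{equation}
\label{eq:goal}
f_j\approx y_j(0)+\sigma B_j .
\end{equation}
Write $x_j(t)=x_j(0)+\int_0^tLx_j\,dt'+M_j(t)$, where $M_j$ is a martingale.

\smallskip
\emph{The drift.} The function $Lx_j$ is bounded and depends only on the particles within distance $2R$ of $x_j$. If there is at most one other particle there, then $Lx_j=\gamma+u(g_j)+v(g_{j-1})$. Otherwise, two consecutive gaps among $g_{j-2},\dots,g_{j+1}$ are at most $2R$. By \eqref{eq:triple},
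\begin{equation}
\label{eq:drift}
\int_0^tLx_j\,dt'\approx\gamma t+\int_0^t\big(u(g_j)+v(g_{j-1})\big)\,dt' .
\end{equation}

Let $w$ be either $u-q\theta\one_{\{1\}}$ or $v+\theta\one_{\{1\}}$. It has zero sum by Lemma \ref{lem:sums}. Take $\chi$ from Lemma \ref{lem:corrector}. The generator $L$ acts on $\chi(g_j)$ as $L_2$ unless a third particle is within $2R$ of $x_j$ or $x_{j+1}$. Therefore
$$
\big|L[\chi(g_j)]-w(g_j)\big|\le Ce^{-cg_j}\,\one\{\min(g_{j-1},g_{j+1})\le2R\},
$$
and the time integral of the right-hand side is $\approx0$ by \eqref{eq:triple}. The martingale
$$
\chi(g_j(t))-\chi(g_j(0))-\int_0^tL[\chi(g_j)]\,dt'
$$
has predictable quadratic variation at most $C\int_0^te^{-cg_j}dt'$. It is $\approx0$ by \eqref{eq:pair} and Doob's inequality. Since $\chi$ is bounded, we conclude that $\int_0^tw(g_j)\,dt'\approx0$. Thus the right-hand side of \eqref{eq:drift} is $\approx\gamma t+q\ell_j-\ell_{j-1}$, which means that $f_j\approx y_j(0)+M_j$.

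\smallskip
\emph{The noise.} Construct the process from independent unit intensity Poisson processes of points $(t,U)\in\R_{\ge0}\times[0,C]$, one for each site $x$ and each $0<|z|\le R$. At such a point, a particle at $x$ jumps to $x+z$ if this site is vacant and $U\le c(x,x+z;\eta)$. Define $N_j(t)$ as the sum of $z$ over the points with $t'\le t$, $x=x_j(t'-)$, and $U\le\bar p(z)$, minus $\gamma t$.

The points used for different $j$ are distinct, and their counting processes have deterministic compensators. Hence they form independent Poisson processes, and the $N_j$ are independent centered random walks with rates $\bar p$.

The jumps of $M_j$ and $N_j$ coincide as long as there is no other particle within $R$ of $x_j$. So the martingale $M_j-N_j$ has predictable quadratic variation at most $C\int_0^t\one\{\min(g_{j-1},g_j)\le R\}\,dt'$, and $M_j\approx N_j$ by \eqref{eq:pair}. Finally, by the Koml\'os--Major--Tusn\'ady theorem \cite{KMT}, we can couple each $N_j$, independently for different $j$, with a Brownian motion so that $\E\|N_j-\sigma B_j\|\le C\ln T$. This proves \eqref{eq:goal}.
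\end{proof}

\begin{corollary}
\label{cor:coupling}
Assume that $|x_j(0)|\le\kappa j$ for all $j$. Then, in the same coupling,
$$
\E\max_{j\le m}\sup_{t\le T}\big|x_j(t)-\gamma t-\sigma Y^K_j(t)\big|\le C\big(m^{3/2}T^{1/4}+m^3\big)\ln^2T,
$$
where $C$ depends only on the rates and on $\kappa$.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:stability}, removing the constants $x_j(0)+j$ from the inputs changes the first $m$ functions by at most $Cm^2$.
\end{proof}

\section{Distribution of the Brownian system}
\label{sec:law}

It is convenient to normalize the Brownian system by setting
$$
Z_j^K:=-\sqrt{\frac{1+q}{2(1-q)}}\;Y_j^K(1),\qquad\xi_r:=\#\{j:Z_j^\infty\le r\}.
$$
We have $Z_1^K\le Z_2^K\le\dots$. Since $\sigma^2/\gamma=(1+q)/(1-q)$, Brownian scaling gives
\begin{equation}
\label{eq:scaling}
\big(\sigma Y_j^K(t)\big)_j\overset{d}{=}\big(-\sqrt{2\gamma t}\,Z_j^K\big)_j .
\end{equation}

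\subsection{Three ensembles}

Let $\phi_0,\phi_1,\dots$ be the orthonormal Hermite functions in $L^2(\R)$, with $\phi_0(x)=\pi^{-1/4}e^{-x^2/2}$. The \emph{discrete Hermite ensemble} $\mathcal P_r$ is the determinantal point process on $\Z_{\ge0}$ with kernel $\mathcal K_r(i,j)=\int_r^\infty\phi_i\phi_j\,dx$.

Let $F_m$ be the distribution function of the largest eigenvalue of the $m\times m$ GUE matrix with weight $e^{-\mathrm{Tr}H^2}$. By the Andr\'eief identity,
\begin{equation}
\label{eq:GUE}
F_m(r)=\det\Big[\int_{-\infty}^r\phi_i\phi_j\,dx\Big]_{i,j=0}^{m-1}=\Prob\big(\min\mathcal P_r\ge m\big).
\end{equation}
The GUE Tracy--Widom distribution \cite{TW1} is the limit
\begin{equation}
\label{eq:TW}
F_{\mathrm{GUE}}(s)=\lim_{m\to\infty}F_m\Big(\sqrt{2m}+\frac{s}{\sqrt2\,m^{1/6}}\Big).
\end{equation}

For $0<q<1$ consider the Mehler kernel
$$
\mathcal M_q(x,y):=\sum_{n\ge0}q^n\phi_n(x)\phi_n(y)=\frac1{\sqrt{\pi(1-q^2)}}\exp\Big(\frac{4qxy-(1+q^2)(x^2+y^2)}{2(1-q^2)}\Big).
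$$
The \emph{Moshe--Neuberger--Shapiro ensemble} is the probability density
\begin{equation}
\label{eq:MNS}
\frac{(1-q)(1-q^2)\cdots(1-q^K)}{K!\;q^{K(K-1)/2}}\,\det\big[\mathcal M_q(\lambda_i,\lambda_j)\big]_{i,j=1}^K
\end{equation}
on $\R^K$. Up to scaling, it describes the eigenvalues of the Hermitian matrix model of \cite{MNS}; see also \cite{J,LW}. As $q\to0$ it turns into GUE.

\subsection{Known results on ASEP}
\label{sec:known}

Consider ASEP with $0<q<1$ started from $\Z_{\le0}$, and let $h_t(x)$ be the number of its particles in $[x,\infty)$ at time $t$. We will use two results.

By \cite[Proposition 11.1]{BO}, for any $r\in\R$ the random variable $h_t\big((1-q)t-r\sqrt{2(1-q)t}\big)$ converges in distribution, as $t\to\infty$, to a $\Z_{\ge0}$-valued random variable $\xi$ that satisfies
\begin{equation}
\label{eq:BO}
\E\prod_{i\ge0}\frac1{1+zq^{\xi+i}}=\E\prod_{k\in\mathcal P_r}\frac1{1+zq^k},\qquad z>0 .
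\end{equation}

Next, let $\pi$ be a Mallows permutation of $\N$: Its values are chosen successively, and $\pi(i)$ is the $k$th smallest unused integer with probability $(1-q)q^{k-1}$. By \cite[Proposition 3.1 and Section 3.4]{BB}, for finite $K$ there is a random $K$-point initial condition, independent of the dynamics, from which ASEP at any time $t$ is distributed as $\{x_i(t):\pi(i)\le K\}$. Here $x_i(t)$ are the particles of the process started from $\Z_{\le0}$, and $\pi$ is independent of them. Also, by \cite[Proposition 2.1]{BB},
\begin{equation}
\label{eq:Mallows}
\Prob\big(\{1,\dots,K\}\subset\{\pi(1),\dots,\pi(n)\}\big)=\prod_{i=0}^{K-1}(1-q^{n-i}),\qquad n\ge0 .
\end{equation}

For $q=0$ we use a different fact. In this case \eqref{eq:Skorokhod} shows that $-Y_m^K(1)$ is the Brownian last passage time across $m$ lines. By \cite{Ba,GTW}, the distribution function of $Z_m^K$ is $F_m$, for any $K\ge m$.

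\subsection{Distributional identities}

\begin{proposition}
\label{prop:law}
Let $0<q<1$.
\begin{enumerate}
\item For any $r\in\R$, the random variable $\xi_r$ is finite and satisfies \eqref{eq:BO}.
\item For finite $K$, the collection $(Z_j^K)_{j\le K}$ is distributed as $(Z_i^\infty:\pi(i)\le K)$, where $\pi$ is an independent Mallows permutation.
\item For finite $K$, the variable $Z_K^K$ is distributed as the largest point of the ensemble \eqref{eq:MNS}.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Corollary \ref{cor:coupling} and \eqref{eq:scaling} to ASEP itself. If $r$ is not an atom of any $Z_j^\infty$, the limit of the height function in Section \ref{sec:known} is $\xi_r$. This proves (1) for all but countably many $r$, and the remaining values follow by right-continuity of both sides of \eqref{eq:BO}. For (2), we also apply the corollary to the $K$-particle ASEP, conditionally on its initial condition, and let $t\to\infty$ in the identity of \cite{BB}.

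Let us prove (3). By (2) and \eqref{eq:Mallows},
\begin{equation}
\label{eq:last}
\Prob\big(Z_K^K\le r\big)=\E\prod_{i=0}^{K-1}\big(1-q^{\xi_r-i}\big).
\end{equation}
Let $Q$ be the diagonal operator with entries $1,q,q^2,\dots$. The right-hand side of \eqref{eq:BO} is the Fredholm determinant $\det\big(1-zQ(1+zQ)^{-1}\mathcal K_r\big)$. Multiplying \eqref{eq:BO} by $\det(1+zQ)$, we obtain
$$
\E\prod_{i=0}^{\xi_r-1}(1+zq^i)=\det\big(1+zQ(1-\mathcal K_r)\big)=\det(1+z\mathcal M_q)_{L^2(-\infty,r)}.
$$
The last equality holds because, in the Hermite basis, $Q$ is the operator $\mathcal M_q$ and $1-\mathcal K_r$ is the projection onto $L^2(-\infty,r)$. We compare the coefficients of $z^K$, using the $q$-binomial theorem on the left:
$$
\frac{q^{K(K-1)/2}}{(1-q)\cdots(1-q^K)}\;\E\prod_{i=0}^{K-1}\big(1-q^{\xi_r-i}\big)=\frac1{K!}\int_{(-\infty,r)^K}\det\big[\mathcal M_q(\lambda_i,\lambda_j)\big]\,d\lambda .
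$$
Together with \eqref{eq:last}, this is the claim.
\end{proof}

\begin{proposition}
\label{prop:sandwich}
Let $0\le q<1$. For any integers $k\ge1$ and $m>2k$, any $K$ with $m\le K\le\infty$, and any $r\in\R$, we have
$$
F_{m+3k}(r)-Cq^k\le\Prob\big(Z_m^K\le r\big)\le F_{m-2k}(r)+Cq^k,
$$
where $C$ depends only on $q$.
\end{proposition}

\begin{proof}
For $q=0$ the middle term is $F_m(r)$, which decreases in $m$ by \eqref{eq:GUE}. Let $q>0$. For a set $S\subset\Z_{\ge0}$, the product $\prod_{i\in S}(1+q^{i-n})^{-1}$ is at most $q^k$ if $\min S\le n-k$, and it is at least $1-Cq^k$ if $\min S\ge n+k$. For $z=q^{-n}$, the two sides of \eqref{eq:BO} are expectations of such products, with $S=\{\xi_r,\xi_r+1,\dots\}$ and $S=\mathcal P_r$. Taking $n=m-k$ and $n=m+2k$, and using \eqref{eq:GUE}, we get
$$
\Prob(\xi_r\ge m)\le F_{m-2k}(r)+Cq^k,\qquad\Prob(\xi_r\ge m+k)\ge F_{m+3k}(r)-Cq^k .
$$
By Proposition \ref{prop:law}, $\Prob(Z_m^K\le r)$ is the probability that at least $m$ of the values $\pi(1),\dots,\pi(\xi_r)$ do not exceed $K$; for $K=\infty$ this is the definition of $\xi_r$. This probability is at most $\Prob(\xi_r\ge m)$. By \eqref{eq:Mallows} with $m$ in place of $K$, it is at least $\Prob(\xi_r\ge m+k)-Cq^k$.
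\end{proof}

\section{Asymptotics}

We now return to an arbitrary exclusion process from Section \ref{sec:def}, with $q$ defined by \eqref{eq:q}. We assume that it has $K\le\infty$ particles and that $|x_j(0)|\le\kappa j$ for a fixed $\kappa$. This includes the step initial condition, packed blocks of any length, periodic configurations on a half-line, and any fixed finite configuration.

\subsection{Fixed number of leading particles}

\begin{theorem}
\label{th:fixed}
Fix $K\le\infty$ and a finite $m\le K$. As $T\to\infty$, we have
$$
\left(\frac{x_j(Tt)-\gamma Tt}{\sigma\sqrt T}\right)_{j\le m}\xrightarrow{\ d\ }\big(Y_j^K(t)\big)_{j\le m},
$$
as processes in $t$, uniformly on compact sets. Moreover, for $q>0$ the following holds as $t\to\infty$.
\begin{enumerate}
\item If $K=\infty$, then for any $r\in\R$ the number of particles in $[\gamma t-r\sqrt{2\gamma t},\infty)$ converges in distribution to the random variable $\xi_r$ determined by \eqref{eq:BO}.
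\item If $K<\infty$, then the limit of the points $(\gamma t-x_j(t))/\sqrt{2\gamma t}$, $j\le K$, is obtained from the corresponding limit for the step initial condition by keeping the ranks $i$ with $\pi(i)\le K$, where $\pi$ is an independent Mallows permutation.
\item If $K<\infty$, then $(\gamma t-x_K(t))/\sqrt{2\gamma t}$ converges in distribution to the largest point of the Moshe--Neuberger--Shapiro ensemble \eqref{eq:MNS}.
\end{enumerate}
\end{theorem}

\begin{proof}
For fixed $m$, the error in Corollary \ref{cor:coupling} is $o(\sqrt T)$. This and Brownian scaling give the first claim. The others follow from \eqref{eq:scaling} and Proposition \ref{prop:law}. In (1) we also use that the $Z_j^\infty$ have no atoms. Indeed, the right-hand side of \eqref{eq:BO} is continuous in $r$, while an atom would produce a jump in the left-hand side.
\end{proof}

\begin{remark}
Part (3) is an analog for $q>0$ of the theorem of Baryshnikov \cite{Ba} and Gravner--Tracy--Widom \cite{GTW}, and we have not seen it stated even for ASEP. As $K\to\infty$ and $q\to1$, the largest point of \eqref{eq:MNS} interpolates between the Tracy--Widom and Gumbel distributions, see \cite{J,LW}.
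\end{remark}

\begin{remark}
The parameter $q$ is invisible in the hydrodynamic equation, whose flux is $\gamma\rho(1-\rho)$. Note also that the speed change enters $q$ only through its effect on a lone particle.
\end{remark}

\subsection{Tracy--Widom asymptotics}

\begin{theorem}
\label{th:KPZ}
Let $\alpha<3/20$. Let $m=m(t)\to\infty$ with $m\le t^\alpha$, and let $K=K(t)$ satisfy $m\le K\le\infty$. The initial condition may depend on $t$, as long as $\kappa$ is fixed. Then for any $s\in\R$
$$
\lim_{t\to\infty}\Prob\left(\frac{\gamma t-2\sqrt{\gamma tm}-x_m(t)}{\sqrt{\gamma t}\;m^{-1/6}}\le s\right)=F_{\mathrm{GUE}}(s).
$$
\end{theorem}

\begin{proof}
By Corollary \ref{cor:coupling} and \eqref{eq:scaling}, the random variable in the statement differs from a copy of $\sqrt2\,m^{1/6}\big(Z_m^K-\sqrt{2m}\big)$ by an error whose expected absolute value is at most
$$
C\big(m^{5/3}t^{-1/4}+m^{19/6}t^{-1/2}\big)\ln^2t .
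$$
This tends to zero for $\alpha<3/20$.

Now apply Proposition \ref{prop:sandwich} with $k=\lceil\ln m\rceil$. Changing $m$ by $O(k)$ shifts $\sqrt{2m}$ by $O(km^{-1/2})=o(m^{-1/6})$. Hence, by \eqref{eq:TW} and the continuity of $F_{\mathrm{GUE}}$, both bounds at the point $r=\sqrt{2m}+s/(\sqrt2\,m^{1/6})$ converge to $F_{\mathrm{GUE}}(s)$.
\end{proof}

\begin{remark}
We do not expect the exponent $3/20$ to be sharp. It comes from adding the errors of all $m$ ranks in Lemma \ref{lem:stability}. For $m$ proportional to $t$, triple collisions are no longer rare, and the present method does not apply.
\end{remark}

\begin{remark}
Theorem \ref{th:coupling} compares whole trajectories. Thus any multi-point KPZ limit for the system $Y^K$, in particular for ranks and times within constant factors of $m$ and $t$, would transfer to all our processes in the same range of $m$. For $q>0$ we have established such a limit only for the one-point distribution.
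\end{remark}

\end{document}
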